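\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Fq}{\F_q}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cZ}{{\mathcal Z}}
\DeclareMathOperator{\PG}{PG}
\DeclareMathOperator{\Res}{Res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{result}[theorem]{Result}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Large arcs in even characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Segre asked how large an arc of $\PG(k-1,q)$ has to be in order to lie on a normal rational curve. For $q$ even and $k$ fixed, the known answers require the size to be within $O(\sqrt q)$ of $q+1$. We prove that there is an absolute constant $c>0$ such that, for $q$ even and $k\geq 6$, every arc with at least $(1-c)q+k$ points lies on a normal rational curve. For fixed $k$ this is best possible, apart from the value of $c$. As a consequence, long MDS codes over fields of even order are generalized Reed--Solomon codes.
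\end{abstract}

\section{Introduction}

An {\em arc} of $\PG(k-1,q)$ is a set of at least $k$ points, no $k$ of which lie in a hyperplane. The classical example is the {\em normal rational curve}
\[\{(1:x:\ldots:x^{k-1}) : x\in\Fq\}\cup\{(0:\ldots:0:1)\}.\]
In 1955 Segre \cite{Segre55} posed three problems, which we recall in the form given in \cite{BTB}. How large can an arc be? Is every arc of size $q+1$ a normal rational curve? From which size on does every arc lie on a normal rational curve?

The first problem is the MDS conjecture. It was settled by Ball \cite{Ball} for prime fields, recently by Kumar \cite{Kumar} and by Chen and Huang \cite{CH} for $q$ even, and by Chen, Huang, Wu and Zhang \cite{CHWZ} in general. Han and Duan \cite{HDodd,HDeven} answered the second one in characteristic at least five and for even $q\geq 2^{15}$.

The third problem asks for the {\em stability} of the normal rational curve, and much less is known about it; see \cite{BL} for a survey. For $q$ even, Bruen, Thas and Blokhuis \cite{BTB} could allow about $\sqrt[3]{q}$ missing points. To our knowledge the best bound so far is the following.

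\begin{result}[Storme, Thas \cite{ST}]
Let $q\geq 4$ be even and $k\geq 5$. Every arc of $\PG(k-1,q)$ with more than $q-\sqrt q/2+k-7/4$ points lies on a normal rational curve.
\end{result}

The square root comes from the plane, where it is the truth: when $q$ is a square, $\PG(2,q)$ has complete arcs of size $q-\sqrt q+1$, see \cite{FHT}. We show that in higher dimensions a constant proportion of the points may be missing.

\medskip
\noindent
{\bf Theorem \ref{main}}
\emph{There is an absolute constant $c>0$ such that, if $q$ is even and $k\geq 6$, then every arc of $\PG(k-1,q)$ with at least $(1-c)q+k$ points lies on a normal rational curve.}
\medskip

Elliptic curves carry arcs of size about $q/2$, see Example \ref{elliptic}. So for $q$ even and fixed $k\geq 6$, the theorem answers Segre's third problem up to the value of $c$. We do not compute $c$, and the case $k=5$ remains open.

In Section \ref{sec:env} we find differential equations for the envelope of the tangent hyperplanes. In Section \ref{sec:rat} we deduce that the arc lies on many rational curves of small degree. In Section \ref{sec:fam} these are glued into a family of normal rational curves, and in Section \ref{sec:const} we prove that the family is constant. All this is done for $k=6$. Section \ref{sec:gen} contains the general case and the statements about codes.

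\section{The envelope of the tangent hyperplanes}
\label{sec:env}

Until Section \ref{sec:gen}, $q=2r$ is a power of $2$, $V=\Fq^6$, and $\cS\subset V$ is a set of vectors representing an arc, with
\[|\cS|=q+5-t,\qquad 1\leq t\leq cq.\]
We first fix a sufficiently large power $\sigma$ of $2$, and then a sufficiently small $c$; neither depends on $q$. The constants in $O(\cdot)$ depend on neither $\sigma$ nor $c$. By {\em almost all} we mean all but a proportion which can be made arbitrarily small by these two choices.

We work over the algebraic closure $K$ of $\Fq$. The coordinatewise $m$-th power of a vector $X$ is denoted by $X^{(m)}$. For $a\in V$ let $\ell_a(X)=X(a)$ be the corresponding linear form on the dual space $V^*$. For $A\subset\cS$ let $A^\perp$ be the subspace where all $\ell_a$, $a\in A$, vanish. We call $A$, and also $A^\perp$, a {\em node}, {\em line}, {\em plane} or {\em solid} when $|A|=5,4,3$ or $2$, respectively. A node $C$ is spanned by $p_C=\det(C,\cdot)$. We write $A+y$ and $A-y$ for adding and removing an element. Coordinates on $A^\perp$ are always taken with respect to a basis of $V$ over $\Fq$ which contains $A$ and has determinant $1$.

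The form $\Phi$ in the next lemma is the envelope of Segre \cite{Segre67} and of Blokhuis, Bruen and Thas \cite{BBT}. We include the proof because we need the normalization.

\begin{lemma}
\label{envelope}
There is a form $\Phi$ of degree $t$ on $V^*$ with the following property. For $A\subset \cS$ let $F_A$ be the restriction of $\Phi\prod_{a\notin A}\ell_a$ to $A^\perp$. Then $F_A=x_0^qx_1+x_0x_1^q$ for every line $A$.
\end{lemma}

\begin{proof}
On a line $A$, the quotient $T_A=(x_0^qx_1+x_0x_1^q)/\prod_{a\notin A}\ell_a$ is a form of degree $t$. The numerator is invariant under $\mathrm{SL}_2(\Fq)$, so at the node $C=A+y$ we may take $x_1=\ell_y$ and $p_C=(1,0)$. Hence $T_A(p_C)=\prod_{a\notin C}\ell_a(p_C)^{-1}$. This value depends on $C$ only; call it $w_C$. Take $E\subset\cS$ of size $t+5$ and put
\[\Phi=\sum_{C\subset E}w_C\prod_{a\in E\setminus C}\frac{\ell_a}{\ell_a(p_C)}.\]
Then $\Phi(p_C)=w_C$ for $C\subset E$, and this follows for all $C$ by induction on $|C\setminus E|$. Indeed, if $y\in C\setminus E$ and $A=C-y$, then $\Phi$ and $T_A$ agree at the nodes $A+a$, $a\in E\setminus A$, and there are more than $t$ of them.
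\end{proof}

For the connection between plane envelopes and the Frobenius map see \cite{HK}. We need it in the form of exact identities. Recall that a polynomial over $K$ is a square if and only if its partial derivatives vanish.

\begin{lemma}
\label{diffeq}
\begin{enumerate}[\rm(i)]
\item On a plane $B$ we have $\nabla F_B=X\times X^{(q)}$. Equivalently, $F_B+H$ is a square, where $H=X_0^qX_1X_2+X_1^qX_0X_2+X_2^qX_0X_1$. The curve $F_B=0$ is reduced and its singular points are ordinary double points.
\item On a solid $I$ we have $\partial_i\partial_jF_I=X_lX_n^q+X_nX_l^q$ whenever $\{i,j,l,n\}=\{0,1,2,3\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Note that $\nabla H=X\times X^{(q)}$. By Lemma \ref{envelope}, $\nabla F_B=X\times X^{(q)}$ holds on each line $B+a$. So $\nabla(F_B+H)=P\eta$, where $P=\prod_{a\notin B}\ell_a$ and $\eta$ is a vector of forms of degree $t-1$. Taking the curl gives $\nabla P\times\eta\equiv 0\pmod P$. Thus $\eta$ is parallel to $\nabla\ell_a$ along $\ell_a=0$, and it vanishes at the nodes. Each of the $q+2-t$ lines contains $q+1-t$ nodes, hence $\eta=0$.

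It follows that the singular points are $\Fq$-rational, so there are finitely many. As $\partial_1\partial_2F_B=X_0^q$, and similarly for the other pairs, each of them has two distinct tangents.

(ii) The degree $q+3$ of $F_I$ is odd, so the four forms $\partial_i\partial_j\partial_lF_I+X_n^q$ are squares of forms of degree $r$. Under $\mathrm{SL}_4(\Fq)$ they transform as the coordinates of a vector. Taking $\ell_a$ as a coordinate, we see from (i) that they vanish on the plane $I+a$. There are $q+3-t>r$ such planes, so the four forms are zero. Now apply Euler's identity to $\partial_i\partial_jF_I$.
\end{proof}

The double points will be used through the following lemma. Over the complex numbers it is contained in \cite{CLN}.

\begin{lemma}
\label{nodal}
Let $G=0$ be a reduced plane curve whose singular points are ordinary double points. Let $\omega$ be a vector of three forms of degree $f$ without a common factor. If $\omega\times\nabla G\equiv 0\pmod G$, then $\deg G\leq f+1$.
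\end{lemma}

\begin{proof}
On the normalization of a component write $\omega=\lambda\nabla G$. At a double point $\omega$ is parallel to both tangents, so it vanishes, while $\nabla G$ has a simple zero along each branch. Hence $\lambda$ is a regular section of $\mathcal O(f+1-\deg G)$. It is not zero, because $\omega$ has no common factor.
\end{proof}

\section{Rational curves of small degree}
\label{sec:rat}

Fix a line $A$. Use coordinates $x_0$, $x_1$ and $\zeta_i=\ell_i$, $i\in A$, such that the point $x_0=0$ of the line is not a node. Put $x_0=1$, $x=x_1$ and $M=x^q+x$. Each $y\in\cS\setminus A$ is a multiple of a vector
\[\bigl(x_y,\,1,\,(z_i(x_y))_{i\in A}\bigr).\]
The values $x_y$ form a set $Y\subseteq\Fq$ of size $q+1-t$, and the $z_i$ are functions on $Y$. Put $T=\prod_{\tau\in\Fq\setminus Y}(x+\tau)$. Our aim is to show that the $z_i$ are rational functions of degree $O(t)$.

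For distinct $i,j\in A$ and the solid $I=A\setminus\{i,j\}$ write
\[F_I=\zeta_i\zeta_jU,\qquad U=\sum U_{\alpha\beta}(x)\zeta_i^\alpha\zeta_j^\beta,\qquad \deg U_{\alpha\beta}\leq q+1-\alpha-\beta.\]
Here $U_{00}=M$. Lemma \ref{diffeq} shows that $U_{20}=U_{02}=0$, and that $U_{\alpha\beta}$ is a square when $\alpha+\beta$ is $1$ or $3$. Write $U_{10}=\varphi_i^2$ and $U_{01}=\varphi_j^2$; then $\varphi_i$ has degree at most $r$ and does not depend on $j$.

For $x\in Y$, the polynomial $U$ vanishes when $x$ is replaced by $x+z_i\zeta_i+z_j\zeta_j$. The coefficients of $\zeta_i$, $\zeta_i\zeta_j$, $\zeta_j^3$ and $\zeta_i^2\zeta_j$ give the following equations on $Y$:
\begin{equation}
\label{jets}
z_i=\varphi_i^2,\qquad U_{11}=0,\qquad (\varphi_j'z_j)^2=U_{03},\qquad (\varphi_j'z_i)^2+U_{11}'z_i=U_{21}.
\end{equation}
The first one is known. It is due to Segre and Bartocci \cite{SB} for hyperovals, and it underlies \cite{Kumar,CH}; see \cite[Lemma 3.5]{HDeven}. We will also use the two equations of third order.

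By the second equation $U_{11}=Mh/T$, where $\deg h\leq t-2$, and so $U_{11}'=h/T$ on $Y$. Write $hT=f^2+xg_{ij}^2$, with $f$ and $g_{ij}$ of degree at most $t-2$. Since $\sqrt x=x^r$ on $\Fq$, taking square roots in \eqref{jets} gives polynomials $Q_1,Q_2$ of degree less than $r$ such that on $Y$
\begin{equation}
\label{third}
\varphi_j'z_j=Q_1,\qquad T\varphi_j'z_i+(f+x^rg_{ij})\varphi_i=TQ_2.
\end{equation}

\begin{definition}
The line $A$ is {\em typical} if $g_{ij}\neq 0$ for all distinct $i,j\in A$.
\end{definition}

The divisibility in the next proof also occurs, in another form, in the papers just mentioned; compare \cite[Lemma 3.7]{HDeven}.

\begin{lemma}
\label{typical}
The proportion of lines which are not typical is $O(t/q)$. For every line $A$ and distinct $i,j,l\in A$, the function $g_{lj}^2z_i+g_{li}^2z_j$ agrees on $Y$ with a polynomial of degree at most $2t$.
\end{lemma}

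\begin{proof}
Take a plane $B$ and let $\delta=X^{(q)}\cdot\nabla$ on it. For $j\in B$ write $F_{B-j}=\zeta_jF_B+\zeta_j^2G_j+\ldots$, where $G_j$ is a form of degree $q+1$ on the plane. A different choice of coordinates changes $G_j$ by a derivative of $F_B$. Since $\delta F_B=0$, it does not change $\delta G_j$. By Lemma \ref{diffeq}(ii) the second derivatives of $G_j$ vanish, so $\delta G_j$ is a square.

In the coordinates of the line $A=B+l$ we have $G_j=\zeta_l\varphi_j^2+\zeta_l^2U_{11}+\ldots$, where $U_{11}$ belongs to the pair $l,j$. Euler's identity gives $\delta U_{11}=(MU_{11})'=(M/T)^2g_{lj}^2$. Therefore
\[\delta G_j\equiv \zeta_l^2(M/T)^2g_{lj}^2\pmod{\zeta_l^3}.\]
Hence $\delta G_j=(Pg_j)^2$, where $P=\prod_{a\notin B}\ell_a$ and $g_j$ is a form of degree $t-2$. Its restriction to $A$ is $g_{lj}$, up to a non-zero constant independent of $j$.

The coordinates of $X^{(q)}$ form a regular sequence, so every vector of forms orthogonal to $X^{(q)}$ equals $w\times X^{(q)}$ for some vector of forms $w$. If $g_j=0$, this applies to $\nabla G_j$, with $w$ constant. The $\zeta_l$-coordinate on $A$ then shows that $\varphi_j^2$ is a combination of $1$ and $x^q$. So $z_j$ is a linear polynomial and $\cS\setminus A$ lies in a hyperplane, a contradiction. Thus $g_j\neq 0$, and it vanishes on at most $t-2$ lines of $B$. This proves the first assertion.

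For the second one, $g_j^2\nabla G_i+g_i^2\nabla G_j$ is orthogonal to $X^{(q)}$. In the same way we obtain $g_{lj}^2\varphi_i^2+g_{li}^2\varphi_j^2=w_0x^q+w_1$, with $w_0,w_1$ of degree at most $2t-4$.
\end{proof}

\begin{theorem}
\label{rational}
Let $A$ be a typical line and $i\in A$. There are polynomials $N_i$ and $D_i\neq 0$ of degree at most $7t$ such that $D_iz_i=N_i$ on $Y$. Moreover, $\psi_i=N_i/D_i$ satisfies
\begin{equation}
\label{even}
\varphi_i^2=\psi_i+M\psi_i'.
\end{equation}
In particular, the simple poles of $\psi_i$ in $K$ belong to $\Fq$.
\end{theorem}

\begin{proof}
Take two further elements $j,l\in A$. Multiply the equations \eqref{third} by $Tg_{li}^2$ and $g_{lj}^2$, respectively, and add them. By Lemma \ref{typical} we get
\[Ex^r\varphi_i=Q\ \text{ on } Y,\qquad\text{where } E=g_{lj}^2g_{ij}\neq 0,\quad \deg Q\leq r+3t.\]
Thus $xE^2\varphi_i^2+Q^2$ vanishes on $Y$, so it equals $MN_i/T$ with $\deg N_i\leq 7t$. Differentiation yields $E^2\varphi_i^2=N_i/T+M(N_i/T)'$. Take $D_i=TE^2$. Finally, at a simple pole of $\psi_i$ the derivative has a double pole, so $M$ must vanish there by \eqref{even}.
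\end{proof}

Put $d=29t$. On a typical line we obtain the vector of polynomials
\[\Gamma_A(x)=\Bigl(\prod_{i\in A}D_i\Bigr)\bigl(x,1,(\psi_i)_{i\in A}\bigr)\]
of degree at most $d$. For every $y\in\cS\setminus A$ the vector $\Gamma_A(x_y)$ is a multiple of $y$, and it is non-zero with at most $d$ exceptions. We also need that these curves are not flat.

\begin{lemma}
\label{curved}
For almost all nodes $C$ the following holds for all distinct $y,j\in C$. The line $C-y$ is typical, $\Gamma_{C-y}(x_y)\neq 0$, and the expansion of $\psi_j$ at $x_y$ has a non-zero quadratic term.
\end{lemma}

\begin{proof}
Only the last claim needs proof. On the plane $B=C\setminus\{y,j\}$, Lemma \ref{diffeq}(i) gives
\[F_B=x_0^q\ell_y\ell_j+\kappa\,x_0^{q-2}\ell_y^2\ell_j^2+\text{terms of higher order in }\ell_y,\ell_j,\]
where $\kappa$ does not depend on the choice of $x_0$. We compute it in two ways, up to non-zero factors. On the line $C-y$ we have $F_B\equiv\zeta_jM+\zeta_j^2\varphi_j^2\pmod{\zeta_j^4}$. So $\kappa$ is $\varphi_j'(x_y)^2$, which by \eqref{even} is the quadratic coefficient of $\psi_j$.

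Now take $l\in B$, and form $U$ for the line $C-l$ and the pair $y,j$. Then $F_B$ is the restriction of $\zeta_y\zeta_j\,\partial U/\partial x$ to $\ell_l=0$. So $\kappa$ is $U_{11}'(x_l)=h(x_l)/T(x_l)$. If $C-l$ is typical, then $h\neq0$, and $h$ has at most $t$ zeros.
\end{proof}

\section{A family of normal rational curves}
\label{sec:fam}

We will often pass between the nodes and the generic point, as follows.

\begin{lemma}
\label{SZ}
A non-zero form of degree $n$ on $A^\perp$ vanishes at a proportion $O(n/q)$ of the nodes containing $A$.
\end{lemma}

\begin{proof}
Choose the remaining elements of the node one by one. At each step, at most $n$ choices make the restriction of the form zero.
\end{proof}

Call a property {\em bounded} if it defines a constructible subset, over $\F_2$, of an affine space, and neither of these depends on $q$ or $\cS$. By Chevalley's theorem, quantifiers over $K$ are allowed in its description. Apply such a property to a list of forms in $X$ of degree $O(t)$, and suppose that the outcome is invariant under scaling $X$. Each defining polynomial becomes either zero, or a non-zero polynomial whose degree is at most a constant times $t$. So the truth value is constant off a projective hypersurface of such degree. By Lemma \ref{SZ}, {\em the property holds for generic $X$ if and only if it holds at almost all nodes}.

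The next lemma glues the curves $\Gamma_A$ together. The interpolation is of the kind used in low degree testing, see \cite{PS}.

\begin{lemma}
\label{glue}
There is a subset $\cS'\subseteq\cS$ with $|\cS\setminus\cS'|=O(t)$, and a non-zero form $W(X;L)$ on $V^*\times V^*$, of degree $O(t)$ in $X$ and $5$ in $L$, such that $W(X;L)=0$ whenever $a\in\cS'$ and $X,L\in a^\perp$. We may assume that $W$ has no non-constant factor independent of $L$.
\end{lemma}

\begin{proof}
Say that a node $C$ {\em fits} if $W(p_C;L)$ is a multiple of $\prod_{a\in C}L(a)$. Quintic forms in $L$ have $252$ coefficients, so this means $251$ linear conditions. Put $n=5000d$ and $n_0=n+2d+5$. Then $252\binom{n+5}{5}>251\binom{n_0}{5}$. Hence for every $\cS_0\subset\cS$ of size $n_0$ we can fix a non-zero $W$, of degree $n$ in $X$, for which all nodes in $\cS_0$ fit.

On a typical line $A$, the $2\times2$ minors formed from the coefficients of $W$ and of $L(\Gamma_A)\prod_{a\in A}L(a)$ have degree at most $n+d$ in $x$. They vanish at the nodes which fit. So if more than $n+d$ nodes of $A$ fit, then all but $d$ of its nodes fit. This is the case if at most $d$ of the nodes $A+a$, $a\in\cS_0\setminus A$, fail to fit.

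Choose distinct $a_1,\ldots,a_{n_0},y_1,\ldots,y_5\in\cS$ at random, and let $\cS_0$ consist of the $a_i$. Let $\pi_j$ be the probability that $\{y_1,\ldots,y_j,a_1,\ldots,a_{5-j}\}$ does not fit. Then $\pi_0=0$. Apply the previous paragraph to $A=\{y_1,\ldots,y_j,a_1,\ldots,a_{4-j}\}$. Markov's inequality and Lemma \ref{typical} give
\[\pi_{j+1}\leq (n_0/d)\,\pi_j+O(t/q).\]
Thus $\pi_5=O(t/q)$. The nodes meeting $\cS_0$ also have proportion $O(t/q)$. So for some $W$ all but a proportion $O(t/q)$ of the nodes fit. By Lemma \ref{SZ} this remains true after removing the factors independent of $L$.

Let $\cS'$ consist of those $a$ for which at least half of the nodes containing $a$ fit. Then $|\cS\setminus\cS'|=O(t)$. For $a\in\cS'$ and $L\in a^\perp$, the form $W(\cdot\,;L)$ vanishes on $a^\perp$ by Lemma \ref{SZ}.
\end{proof}

The {\em Chow form} of a reduced curve of degree $5$ is the form $R(Z,L)$ of bidegree $(5,5)$ which vanishes when the hyperplanes $Z$ and $L$ have a common point on the curve. A point $y$ is on the curve if and only if $R$ vanishes on $y^\perp\times y^\perp$. The next theorem plays the role that the converse of Abel's theorem \cite{Griffiths} has in the theory of webs.

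\begin{theorem}
\label{family}
There is a form $R_X(Z,L)$ of bidegree $(5,5)$ with the following properties.
\begin{enumerate}[\rm(i)]
\item Its coefficients are forms in $X$ of a common degree $O(t)$. They are $\sigma$-th powers and have no common factor.
\item If $a\in\cS'$ and $X\in a^\perp$, then $R_X$ vanishes on $a^\perp\times a^\perp$.
\item For generic $X$ it is the Chow form of a normal rational curve.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{glue}, almost all nodes $X$ have the following property: $W(X;L)=\prod_{i=1}^5L(y_i)$ with independent vectors $y_i$ satisfying $X(y_i)=0$, and
\begin{equation}
\label{leaf}
W(X+sZ;L)\equiv 0\pmod{s^\sigma}\qquad\text{for all } Z,L\in y_i^\perp.
\end{equation}
As $\sigma$ is fixed, this is a bounded property of $X$ and the Hasse derivatives of $W$ of order less than $\sigma$. So it holds for generic $X$. In particular, for $0<j<\sigma$ the coefficient of $s^j$ in $W(X+sL;L)$ is divisible by $W$ over $K(X)$, and then in $K[X,L]$ by Gauss's lemma. Its degree in $X$ is smaller than that of $W$, so it is zero.

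Let $i<\sigma$, and let $f(Z,L)$ be the part of degree $i$ in $Z$ of $W(X+Z;L)$. What we have just proved gives $f(Z+sL,L)=f(Z,L)$. Hence $\lambda^if(Z,L+\lambda Z)=f(L,L+\lambda Z)$. The right-hand side has degree at most $5$ in $\lambda$, so $f=0$ if $i>5$. That is, the Hasse derivatives of $W$ in $X$ of orders $6,\ldots,\sigma-1$ vanish.

Write $W=\sum c_\alpha(L)X^\alpha$, where all exponents are less than $\sigma$ and the $c_\alpha$ have coefficients in $K[X^{(\sigma)}]$. Suppose that some $\alpha$ with $|\alpha|>5$ occurs. Collecting binary digits of its entries, we find $\beta$ with $5<|\beta|\leq 5+\sigma/2$ and $\binom{\alpha}{\beta}$ odd. Then the Hasse derivative of order $\beta$ is not zero, a contradiction. So $|\alpha|\leq5$, and all the $|\alpha|$ are equal, being congruent modulo $\sigma$. Put $R_X(Z,L)=\sum c_\alpha(L)Z^\alpha$. Then (i) holds, and
\begin{equation}
\label{taylor}
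W(X+sZ;L)\equiv R_X(X+sZ,L)\pmod{s^\sigma}.
\end{equation}
The right-hand side has degree at most $5$ in $s$. So (ii) follows from Lemma \ref{glue}.

Now let $X$ be generic, and let $\cZ$ be the set of points $y$ such that $R_X$ vanishes on $y^\perp\times y^\perp$. By \eqref{leaf} and \eqref{taylor}, for $Z=X$ the form $R_X(Z,\cdot)$ is a product of five independent linear forms, given by points of $\cZ$ on the hyperplane $Z$. This is a bounded property of $(R_X,Z)$ which does not involve $\sigma$. No non-zero polynomial of degree less than $\sigma$ over $K(X^{(\sigma)})$ vanishes at $X$. As $\sigma$ is large, the property holds for generic $Z$ as well.

Conversely, every point of $\cZ$ on $Z$ gives a factor of $R_X(Z,\cdot)$. So a generic hyperplane meets $\cZ$ in exactly five independent points. Up to isolated points, $\cZ$ is therefore a curve of degree $5$. Its Chow form divides $R_X$, and by comparing degrees $R_X$ is this Chow form. If the curve is irreducible, then it spans the space, so it is a normal rational curve.

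Suppose that it is reducible. Then there is a node $C\subset\cS'$ as in Lemma \ref{curved}, such that $R_{p_C}$ is the Chow form of a reduced reducible curve meeting the hyperplane $p_C$ in exactly the five points of $C$. Take $y,j\in C$ on different components and put $A=C-y$. The degree of the component $\cC_1$ through $y$ is $|\cC_1\cap C|$. So its span is generated by $\cC_1\cap C$ and one point off $p_C$, and it meets $\langle A\rangle$ in $\langle\cC_1\cap A\rangle$. In the coordinates of the line $A$, the $j$-th coordinate on $\cC_1$ is therefore a linear combination of the first two.

Along $A$ the form $L(\Gamma_A)$ is a factor of $W$, as in the proof of Lemma \ref{glue}. By \eqref{taylor} and Hensel's lemma, the point $\Gamma_A(x)$ agrees modulo $(x+x_y)^\sigma$ with a branch of $\cC_1$. Thus $\psi_j$ has no quadratic term at $x_y$, contrary to Lemma \ref{curved}.
\end{proof}

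\section{The family is constant}
\label{sec:const}

\begin{theorem}
\label{constant}
The form $R_X$ does not depend on $X$. Hence $\cS'$ lies on a normal rational curve.
\end{theorem}

Suppose the contrary. Let $\nu\geq\sigma$ be the largest power of $2$ such that all coefficients of $R_X$ are $\nu$-th powers. Their $\nu$-th roots, of degree $e\geq1$ say, are the coefficients of a form $\hat R_X$. Put $m=q/\nu$. Since $\nu e=O(t)$, we have
\[e=O(cm),\qquad m\leq q/\sigma.\]
Call $X$ {\em regular} if $\hat R_X$ is the Chow form of a normal rational curve $\cC_X$. The generic point is regular. For $a\in\cS'$ put $\hat a=a^{(m)}$, the coordinatewise $\nu$-th root of $a$. Take $\nu$-th roots in Theorem \ref{family}(ii), and differentiate along $a^\perp$. We find that
\begin{equation}
\label{fixed}
\hat R_X\text{ and }\partial_v\hat R_X\text{ vanish on }\hat a^\perp\times\hat a^\perp\quad\text{whenever } X,v\in a^\perp.
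\end{equation}
In particular, at a regular node $X=p_C$ with $C\subset\cS'$, the hyperplane $X^{(m)}$ meets $\cC_X$ transversally in the five points $\hat a$, $a\in C$.

A curve with parametrization $u(s)$ has Chow form $\Res(Z\circ u,L\circ u)$. Let $\dot u$ be a first order variation of $u$, and let $Z,L$ pass through $u(s)$. Then the variation of the resultant is
\begin{equation}
\label{variation}
Z(\dot u(s))L(u'(s))+L(\dot u(s))Z(u'(s))
\end{equation}
times the resultant of the two quartic cofactors. So it vanishes on $u(s)^\perp\times u(s)^\perp$ if and only if $\dot u(s)\in\langle u(s),u'(s)\rangle$. In this case we say that the point $u(s)$ is {\em fixed}. If all points are fixed, then $\dot u$ comes from scaling and reparametrization. Thus the map from parametrizations to Chow forms is smooth onto its image, and $\partial_v\hat R_X$ determines a variation $\partial_vu$ up to these trivial ones.

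\begin{lemma}
\label{generic}
Almost all nodes $X=p_C$ are regular, with $C\subset\cS'$, and have the following properties. There are vectors $\Pi(s)$ and $\xi(s)$, regular at the parameters of the points $\hat a$, $a\in C$, such that
\[\partial_vu(s)\equiv v(\Pi(s))\,\xi(s)\pmod{\langle u(s),u'(s)\rangle}\qquad\text{for all } v\in V^*.\]
At $\hat a$ the vector $\Pi$ spans $\langle a\rangle$ and $\xi\notin\langle u,u'\rangle$. Furthermore, for every line $A\subset C$ and $b\in A$,
\begin{enumerate}[\rm(i)]
\item the derivative $\Pi'$ at $\hat b$ is not in $\langle A\rangle$;
\item if $v\in A^\perp\setminus\langle X\rangle$, and $L$ is the hyperplane through the points $\hat a$, $a\in A$, which is tangent to $\cC_X$ at $\hat b$, then $L(\partial_vu(s))$ has a simple zero at $\hat b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bar X$ be a second variable hyperplane. A non-zero form of degree $O(e)$ in $X$ and $O(1)$ in $\bar X$ stays non-zero after substituting $\bar X=X^{(m)}$, since its degree in $X$ is less than $m$. The result has degree $O(q/\sigma)$. As in Section \ref{sec:fam}, it follows that a bounded property of $(X,\hat R_X,\nabla\hat R_X,\bar X)$ holds for generic $(X,\bar X)$ if and only if it holds at almost all nodes with $\bar X=X^{(m)}$. Here the property must be invariant under scaling $X$ and $\bar X$, and must not involve $\sigma$. For generic $(X,\bar X)$, the five points of $\cC_X$ on $\bar X$ are independent generic points of the curve.

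By \eqref{fixed}, at a node the directions $v$ fixing $\hat a$ form a subspace of codimension at most $1$. So for generic $X$ the same holds at every point of $\cC_X$. Suppose that all points are fixed in all directions. Then $\hat R_X$ divides each $\partial_v\hat R_X$ as a form in $(Z,L)$. So the ratios of its coefficients are squares. Having no common factor, the coefficients themselves are squares, contrary to the choice of $\nu$. This gives the factorization with $\Pi,\xi\neq0$ for generic $X$, and then at the five points $\hat a$ of almost all nodes.

By \eqref{fixed}, $\Pi$ spans $\langle a\rangle$ at $\hat a$, and these five values are independent. Euler's identity gives $X(\Pi)=0$. Hence for generic $X$ the curve $\Pi(s)$ spans the hyperplane $X$.

Identify a hyperplane $L$ with the polynomial $L(u(z))$. The hyperplanes containing the tangent at $u(s)$ are spanned by $(z+s)^2z^i$, $0\leq i\leq3$. Their values at $\partial_vu(s)$ have degree at most $7$ in $s$. So, as a map to projective space, $\Pi$ has degree at most $7$. If it were a function of $s^2$, it could span only four dimensions instead of five. Thus $\Pi$ and $\Pi'$ are independent at a generic point.

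It is enough to check (i) and (ii) for generic $(X,\bar X)$, with the values of $\Pi$ in the place of the elements of $C$. The vectors $\Pi$ and $\Pi'$ at $\hat b$, together with the values of $\Pi$ at three further generic points, span the hyperplane $X$. This is (i). It also shows that $v(\Pi(s))$ has a simple zero at $\hat b$. The hyperplane $L$ is generic among those containing the tangent at $\hat b$, so $L(\xi)\neq0$ there. In characteristic two both $L(u(s))$ and $L(u'(s))$ vanish at $\hat b$ to order at least $2$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{constant}]
We will find many points where the envelope of a plane is tangent to a line field of small degree. By averaging, there is a plane $B\subset\cS'$ with at least $q/2$ {\em good} lines $B+a$, $a\in\cS'$. Here good means typical and containing a node as in Lemma \ref{generic}. Mark one such node on each good line, and fix $b\in B$.

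For regular $X\in B^\perp$, parametrize $\cC_X$ by $u(s;X)$ so that the three points coming from $B$ have parameters $0,1,\infty$, with $\hat b$ at $s=0$. Up to a scalar this parametrization is unique. By the smoothness noted above it is a regular function of the Chow form, so its coefficients are forms of degree $O(e)$ in $X$. Let $Z_s,L_s$ be the hyperplanes $(z+s)h_1(z)$ and $(z+s)h_2(z)$, for two fixed quartics $h_1,h_2$. Define the vector $\tilde\Pi(s;X)$ by
\[v(\tilde\Pi)=(\partial_v\hat R_X)(Z_s,L_s)\qquad\text{for all } v\in V^*.\]
After clearing denominators it has degree $O(1)$ in $s$ and $O(e)$ in $X$. We have $X(\tilde\Pi)=0$, and $\tilde\Pi(0;X)\in\langle b\rangle$ by \eqref{fixed}. By \eqref{variation}, at the marked nodes $\tilde\Pi$ is a multiple of $\Pi$, and for general $h_1,h_2$ it is not zero at $s=0$. Put
\[\omega(X)=\frac{\partial\tilde\Pi}{\partial s}(0;X)\ \bmod\langle B\rangle,\qquad \Psi(X)=X^{(m)}\Bigl(\frac{\partial u}{\partial s}(0;X)\Bigr).\]
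Then $\omega$ is a vector of three forms of degree $O(e)$ on the plane, and $\Psi$ is a form of degree at most $2m$. Neither vanishes at the marked nodes. Finally, let
\[\Phi'=F_B\Big/\prod_{a\in\cS'\setminus B}\ell_a,\]
which has degree $O(t)$.

\medskip
\noindent{\em Claim. Each good line contains at least $m/2$ points which lie on $\Psi=0$ and on no other line $B+y$, $y\in\cS'$, and which are smooth points of $\Phi'=0$ with $\nabla\Phi'$ parallel to $\omega\neq0$.}
\medskip

Take a good line $A=B+a$, and let $X(x)$ be its point with coordinate $x$, as in Section \ref{sec:rat}. The hyperplanes through the four points $\hat\imath$, $i\in A$, form a pencil $L^w$, with $X(x)^{(m)}=L^{x^m}$. Let $s=\mu(w;x)$ be the parameter of the fifth point of $\cC_{X(x)}$ on $L^w$. This is a M\"obius function of $w$, whose coefficients have degree $O(e)$ in $x$. Let $w=\rho(x)$ be its zero. At the marked node, Lemma \ref{generic}(ii) says that $\partial\mu/\partial x\neq0$ for $w=\rho(x)$. So $\rho'$ is not identically zero.

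At every regular node $A+y$ with $y\in\cS'$, the vector $\tilde\Pi(\mu(x^m;x);X(x))$ is a multiple of $y$, by \eqref{fixed}. So is $\Gamma_A(x)$. There are $q-O(t)$ such nodes and the degrees are $O(m+t)$, hence the two vectors are proportional for all $x$. Write $\tilde\Pi=(x\tilde\Pi_1,\tilde\Pi_1,(\tilde\Pi_i)_{i\in A})$. By Lemma \ref{generic}(i), $\tilde\Pi_1$ is a non-zero function of $(w,x)$. It stays non-zero for $w=x^m$, as its degree in $x$ is less than $m$. Thus
\begin{equation}
\label{formula}
\psi_i(x)=\frac{\tilde\Pi_i}{\tilde\Pi_1}\bigl(\mu(x^m;x);X(x)\bigr)\qquad(i\in A).
\end{equation}

Both $\tilde\Pi_1$ and $\tilde\Pi_a$ vanish at $s=0$. For all but $O(e)$ values of $x$, the point $X(x)$ is regular, $\rho(x)$ is finite, $\rho'(x)\neq0$, and $\tilde\Pi_b$ and $\partial\tilde\Pi_1/\partial s$ are non-zero at $s=0$. The equation $x^m=\rho(x)$ has at least $m$ roots, counted with multiplicity. A root of multiplicity $j$ is a zero of $\rho'$ of order at least $j-1$. So there are $m-O(e)\geq m/2$ distinct roots $\tau$ outside the exceptional values, and they are simple.

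For such a $\tau$ the hyperplane $X(\tau)^{(m)}$ is tangent to the curve at $\hat b$. Hence $\Psi$ vanishes at $X(\tau)$, and this point is not a node $A+y$ with $y\in\cS'$. By \eqref{formula}, $\psi_b$ has a simple pole at $\tau$, so $\tau\in\Fq$ by Theorem \ref{rational}. Also by \eqref{formula}, $\psi_a$ is regular at $\tau$, and $\omega$ is a non-zero multiple of $(\tau,1,\psi_a(\tau))$ there. By \eqref{even} we have $\psi_a(\tau)=\varphi_a(\tau)^2$. Since $F_B=\zeta_a(M+\zeta_a\varphi_a^2+\ldots)$, the curve $\Phi'=0$ is smooth at $X(\tau)$, with tangent $\tau+x+\psi_a(\tau)\zeta_a=0$. This proves the claim.

\medskip
The claim gives at least $qm/4$ distinct points, which we now count in another way. Remove the common factor of $\omega$. Let $G$ be the product of the common irreducible factors of $\Psi$ and $\Phi'$, so $\deg G\leq2m$. By Lemma \ref{diffeq}(i), $\Phi'$ is reduced and its singular points are ordinary double points.

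By B\'ezout's theorem, $O(tm)$ of our points lie off $G$. Next consider the components $G_1$ of $G$ which do not divide $\omega\times\nabla G_1$. Each contains at most $\deg G_1(\deg G_1+O(e))$ of our points, which gives $O(m^2)$ in total. The remaining components have total degree $O(e)$ by Lemma \ref{nodal}, so they contain $O(e)$ points of each good line. Therefore
\[qm/4\leq O(tm+m^2+eq)=O(c+1/\sigma)\,qm,\]
a contradiction. So $R_X$ is constant, and Theorem \ref{family} shows that $\cS'$ lies on a normal rational curve.
\end{proof}

\section{The general case and MDS codes}
\label{sec:gen}

We need two known results. Recall that $k+2$ points of an arc lie on a unique normal rational curve, and that this curve is defined over $\Fq$.

\begin{result}[Seroussi, Roth \cite{SR}]
\label{extension}
Let $4\leq k\leq n-\lfloor(q-1)/2\rfloor$. If a point forms an arc together with $n$ points of a normal rational curve of $\PG(k-1,q)$, then it lies on that curve.
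\end{result}

\begin{result}[{\cite[Corollary 25]{BL}}]
\label{projection}
Let $4\leq k\leq q-1$. If the projection of an arc of $\PG(k-1,q)$ from any $k-3$ of its points lies on a conic, then the arc lies on a normal rational curve.
\end{result}

\begin{theorem}
\label{main}
There is an absolute constant $c>0$ such that, if $q$ is even and $k\geq 6$, then every arc of $\PG(k-1,q)$ with at least $(1-c)q+k$ points lies on a normal rational curve.
\end{theorem}

\begin{proof}
Write the size as $q+k-1-t$, so that $0\leq t\leq cq-1$. First let $k=6$. After removing a point if $t=0$, Theorem \ref{constant} shows that all but $O(cq)$ points lie on a normal rational curve. By Result \ref{extension} so do the others.

Now let $k>6$. For $k\geq q$ an arc has at most $k+1$ points \cite{BL}, so $k\leq q-1$. Projection from $k-6$ of the points gives an arc of $\PG(5,q)$ with the same $t$, which lies on a normal rational curve. Projecting from three further points we get a subset of a conic. Result \ref{projection} finishes the proof.
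\end{proof}

The following well-known example shows that $c$ cannot exceed $1/2$.

\begin{example}
\label{elliptic}
Let $E$ be an ordinary elliptic curve over $\Fq$, $q$ even. Then $E(\Fq)$ has a subgroup $H$ of index $2$, and $|H|\geq(\sqrt q-1)^2/2$. Embed $E$ in $\PG(k-1,q)$ by the divisor $(k-1)O+P$, where $P\in E(\Fq)\setminus H$. No $k$ points of $H$ add up to $P$, so $H$ is an arc. If $|H|>2k$, then every quadric containing $H$ contains $E$. Hence $H$ is not on a normal rational curve.
\end{example}

\begin{corollary}
Fix $k\geq 6$. For all large even $q$, the size $m'$ of the second largest complete arc of $\PG(k-1,q)$ satisfies $(\sqrt q-1)^2/2\leq m'<(1-c)q+k$. In particular, $q+1-m'$ has order of magnitude $q$. \qed
\end{corollary}

The columns of a generator matrix of a linear MDS code form an arc. It lies on a normal rational curve if and only if the code is a generalized Reed--Solomon code, where we allow $\infty$ as an evaluation point. Both classes of codes are closed under duality, so we also have the following.

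\begin{corollary}
Let $q$ be even. A linear $[n,k]$ MDS code over $\Fq$ with $\min\{k,n-k\}\geq 6$ and $\max\{k,n-k\}\geq(1-c)q$ is a generalized Reed--Solomon code. \qed
\end{corollary}

\begin{remark}
Theorem \ref{main} is false for $k=3$ and $k=4$, because of hyperovals and of Segre's arcs $(1:x:x^{2^i}:x^{2^i+1})$. For $k=5$ the proof of Lemma \ref{generic} breaks down: there $\Pi$ has degree at most $6$ and spans four dimensions, so it might be a function of $s^2$.
\end{remark}

\end{document}
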